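\documentclass[a4paper,10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\Do}{D^\circ}
\newcommand{\tDo}{\widetilde D^\circ}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mmu}{\mathcal M^{\hat\mu}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Tr}{Tr}
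\DeclareMathOperator{\Gr}{Gr}

\title{The motivic Milnor fibre determines\\ the Milnor fibration up to concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two isolated hypersurface singularities in $d\ge3$ variables with the same motivic Milnor fibre have concordant Milnor fibrations. If their links are homotopy spheres of dimension at least five, then they are cobordant as knots. This follows from a complete classification of Milnor fibrations up to concordance. The invariants are the Hodge spectrum modulo $1+t$ and finitely many integers modulo $2$, which are given by a formula of A'Campo type involving the double intersections of a resolution.

As applications, we show that Galois conjugate singularities have concordant Milnor fibrations, that the spectrum alone does not determine the concordance class, and that algebraic knots generate a subgroup $\Z^\infty\oplus(\Z/2)^\infty$ of the knot cobordism group in every odd dimension at least five.
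\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}
Let $f:(\C^d,0)\to(\C,0)$ be a polynomial germ with an isolated critical point. The Milnor fibration $f/|f|$ is an open book on a small sphere $S^{2d-1}$, whose binding is the link $K_f$, see \cite{Mil68}. The motivic Milnor fibre $\cS_f$ of J.~Denef and F.~Loeser \cite{DL98,DL02} is an element of a Grothendieck ring of varieties. The two objects share numerical invariants, such as the characteristic polynomial of the monodromy, but neither determines the other, see \cite[\S1.3]{CFP}.

J.-B.~Campesato, G.~Fichou and A.~Parusi\'nski \cite{CFP} construct a space that contains models of both. They deduce that $\cS_f$ can be recovered from A'Campo's model of the Milnor fibration, regarded as a stratified space over a resolution. Here we study the opposite direction: how much of the open book can be recovered from the class $\cS_f$ alone? The scissor relations forget how the strata of a resolution are glued together, so one might expect to recover only numerical data. We show that one recovers the open book up to concordance.

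This ties the question to an older one, the classification of algebraic knots up to cobordism. L\^e D.~T. \cite{Le72} shows that cobordant algebraic knots in $S^3$ are isotopic, and Ph.~Du~Bois and F.~Michel \cite{DM93} show that this fails in high dimensions. There, J.~Levine \cite{Lev69} reduces the cobordism of spherical knots to the Witt equivalence of their integral Seifert forms; see \cite{BM97} for non-spherical links. However, the integral Seifert form of a singularity is rarely known. Its Witt class over $\mathbb R$ is given by the spectrum, by work of J.~Steenbrink \cite{St77} and A.~N\'emethi \cite{Nem95}. V.~Blanl\oe il and O.~Saeki \cite{BS} use this real class and the Fox--Milnor relation to study Brieskorn knots. To our knowledge, the Witt class over $\Z$ had not been expressed in terms of algebro-geometric data for a general isolated singularity. We give such an expression.

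Several ideas in the proof have precedents. The decomposition of a Witt class into Hermitian forms goes back to J.~Milnor \cite{Mil69}, and its integral version to N.~Stoltzfus \cite{Sto77}. For periodic maps, torsion invariants of Witt classes are computed from fixed points in \cite{ACH77}. Classes of varieties are related to the cobordism of self-dual complexes in \cite{BSY10}. Our local description of nearby cycles is that of A.~Beilinson \cite{Bei87} and C.~Sabbah \cite{Sab90}.

\subsection{Set-up}\label{ss:setup}
By a \emph{singularity} we mean a polynomial germ $f:(\C^d,0)\to(\C,0)$, $d\ge2$, with an isolated critical point. We set $n=d-1$. Two singularities that are being compared always have the same number of variables.

Let $B$ be an open Milnor ball and let $M\to B$ be the restriction of a projective embedded resolution of $f$ that is an isomorphism over $B\setminus\{0\}$. We write $\sum_{i\in I}N_iD_i$ for the divisor of $f$ on $M$, and $D$ for its support, which has simple normal crossings. For $\varnothing\ne J\subset I$ we put
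$$D_J=\bigcap_{j\in J}D_j\qquad\text{and}\qquad \Do_J=D_J\setminus\bigcup_{i\notin J}D_i.$$
Since $f$ is reduced, every $D_i$ with $N_i>1$ is exceptional, hence projective.

We say that the Milnor fibrations of $f$ and $g$ are \emph{concordant} if they are the restrictions to the two boundary spheres of an open book on $S^{2d-1}\times[0,1]$. Such an open book consists of a properly embedded compact submanifold of codimension two with trivialised normal bundle, and of a smooth fibration of its complement over $S^1$ that is the angular coordinate near this submanifold.

\subsection{Outline of the paper and main results}
The motivic Milnor fibre is taken in the localised Grothendieck ring $\Mmu$, see \S\ref{ss:ring}. Our main result is the following.

\begin{thmx}\label{thm:A}
Let $f$ and $g$ be singularities in $d\ge3$ variables with $\cS_f=\cS_g$. Then their Milnor fibrations are concordant. If $d\ge4$ and $K_f$ is a homotopy sphere, then so is $K_g$, and these two knots are cobordant.
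\end{thmx}

We deduce it from a classification. Call a pair $(p,m)$ \emph{admissible} if $p$ is a prime, $m\ge3$ is an integer, and some power of $p$ is congruent to $-1$ modulo $m$. For such a pair and for $k\ge0$, let $\nu_i$ be the $p$-adic valuation of $N_i$ and set
\begin{equation}\label{eqn:e}
e_f(p,m,k)=\sum_{\substack{(i,j)\in I^2\\ m\mid N_i,\ m\mid N_j}}\chi\big(\Do_{\{i,j\}}\big)\;p^{\min(\nu_i,k)}\,\max(\nu_j-k,0)\quad\in\Z/2.
\end{equation}
The sum includes the terms with $i=j$. It vanishes unless $mp^{k+1}$ divides some $N_j$, so only finitely many of these numbers are non-zero.

\begin{thmx}\label{thm:B}
The numbers $e_f(p,m,k)$ do not depend on the resolution. For singularities $f$ and $g$ in $d\ge3$ variables, the following conditions are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
\item The Milnor fibrations of $f$ and $g$ are concordant.
\item The Seifert forms of $f$ and $g$ are Witt equivalent over $\Z$.
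\item $\Sp(f)\equiv\Sp(g)$ modulo $1+t$, and $e_f(p,m,k)=e_g(p,m,k)$ for all admissible $(p,m)$ and all $k\ge0$.
\end{enumerate}
If $d\ge4$ and both links are homotopy spheres, these conditions hold if and only if $K_f$ and $K_g$ are cobordant.
\end{thmx}

In Section \ref{sec:witt}, we give a complete list of Witt invariants of a Seifert form. It consists of signatures and of $p$-adic invariants, which measure how the eigenspaces of the monodromy are glued inside the Milnor lattice. Section \ref{sec:acampo} is the core of the paper. There we localise the $p$-adic invariants on A'Campo's model, identify them with \eqref{eqn:e}, and prove Theorem \ref{thm:B}.

In Section \ref{sec:motivic}, we recover \eqref{eqn:e} from $\cS_f$ by counting cohomology classes of odd weight on fixed loci of $p$-groups. This gives Theorem \ref{thm:A}. We also show that the concordance class is unchanged when an automorphism of $\C$ is applied to the coefficients of $f$, see Corollary \ref{cor:galois}.

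In Section \ref{sec:torsion}, we show that the second half of condition (iii) cannot be omitted. In particular, Theorem \ref{thm:A} uses more of $\cS_f$ than its spectrum.

\begin{thmx}\label{thm:C}\leavevmode
\begin{enumerate}[label=(\roman*),nosep]
\item For every $d\ge3$, there are two singularities with the same spectrum whose Milnor fibrations are not concordant. For $d\ge5$, their links can be chosen to be homotopy spheres.
\item For every $d\ge4$, the links of singularities in $d$ variables that are homotopy spheres generate a subgroup of the knot cobordism group $C_{2d-3}$ isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$.
\end{enumerate}
\end{thmx}

\subsection{Notation}
The spectrum $\Sp(f)=\sum t^\alpha$ is an element of the group ring $\Z[t^\Q]$, normalised so that $0<\alpha<d$. Thus $\Sp(z^q)=t^{1/q}+\dots+t^{(q-1)/q}$, and $\Sp$ is multiplicative for sums of germs in separate variables \cite{SS85}. We write $G^\infty$ for a countably infinite direct sum of copies of $G$.

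If a bounded complex $C$ over a discrete valuation ring has cohomology of finite length, we denote by $\ell(C)\in\Z/2$ the parity of the total length of its cohomology. This quantity is additive in distinguished triangles.

\section{Seifert forms and concordance}\label{sec:witt}
In this section, we recall the topological meaning of Witt equivalence and give a complete set of invariants for it.

\subsection{Witt equivalence}
Fix $d$. A \emph{Seifert lattice} is a free $\Z$-module $H$ of finite rank with a unimodular bilinear form $L$, such that the automorphism $T$ defined by
\begin{equation}\label{eqn:T}
L(Tx,y)=(-1)^dL(y,x)
\end{equation}
has only roots of unity as eigenvalues. Then $T$ is an isometry of $L$, and the form $S(x,y)=L((1-T)x,y)$ is $(-1)^n$-symmetric. We say that $L$ is \emph{metabolic} if it vanishes on a sublattice of half rank, and that $L$ and $L'$ are \emph{Witt equivalent} if $L\oplus(-L')$ is metabolic. By Witt cancellation, this is the same as equality in the Witt group of unimodular bilinear forms.

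Let $F$ be the Milnor fibre of $f$. The Seifert form $L_f$ makes $H_f=H_n(F,\Z)$ a Seifert lattice. The form $S$ is the intersection form up to sign, and $L_f$ identifies $(H_f,T)$ with $H^n(F,\Z)$ equipped with the monodromy or its inverse. Our formulae are insensitive to this choice. For a sum of germs in separate variables, the Seifert form is the tensor product up to a sign depending only on the numbers of variables, and $T$ is the tensor product \cite{Sak74}. In particular $L_{f+z^2}=\pm L_f$. For $d\ge4$, the link $K_f$ is a homotopy sphere if and only if $\det(1-T)=\pm1$, see \cite[Theorem 8.5]{Mil68}.

\begin{thm}[Quinn, Levine]\label{thm:QL}\leavevmode
\begin{enumerate}[label=(\roman*),nosep]
\item For $d\ge3$, the Milnor fibrations of $f$ and $g$ are concordant if and only if $L_f$ and $L_g$ are Witt equivalent.
\item For $d\ge4$, the Witt class of the Seifert form is an injective homomorphism on the cobordism group $C_{2d-3}$ of homotopy spheres of codimension two in $S^{2d-1}$.
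\end{enumerate}
\end{thm}

\begin{proof}
Part (ii) is proved in \cite{Lev69}. By \cite[Theorem 1.1]{Qui79}, an open book on the boundary of a compact manifold $X$ of dimension $2d\ge6$ extends to $X$ if and only if an obstruction vanishes; see also \cite{Ran98}. For simply connected $X$, this obstruction lies in the Witt group of unimodular bilinear forms over $\Z$ with no symmetry condition. It is represented by $H_d(X,Y)$, where $Y$ is obtained from a page by attaching cells of dimension less than $d$ so that $(X,Y)$ is $(d-1)$-connected. The form is the intersection of relative cycles, after the boundary of one of them has been pushed to the opposite page.

For $X=S^{2d-1}\times[0,1]$ we can take for $Y$ the two Milnor fibres joined by an arc, since they are $(d-2)$-connected. Then $H_d(X,Y)=H_f\oplus H_g$, and the intersection numbers are linking numbers in the two boundary spheres. Hence the form is $L_f\oplus(-L_g)$ up to sign.
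\end{proof}

\subsection{Signatures}
Let $(H,L)$ be a Seifert lattice and let $\lambda$ be a root of unity. On the generalised $\lambda$-eigenspace of $T$ in $H\otimes\C$, consider the non-degenerate Hermitian form $i^nS(x,\bar y)$ if $\lambda\ne1$, and $i^dL((1+T)x,\bar y)$ if $\lambda=1$. We denote its signature by $\sigma_\lambda(L)$.

By the Hodge-theoretic formula for the equivariant signature \cite{St77,Nem95},
\begin{equation}\label{eqn:sign}
\sigma_\lambda(L_f)=\pm\sum_{\alpha\,:\,\exp(2\pi i\alpha)=\lambda}(-1)^{\lfloor\alpha\rfloor},
\end{equation}
where $\alpha$ runs over the spectral numbers of $f$, and the sign depends only on $d$ and $\lambda$. The case $\lambda=1$ is the case $\lambda=-1$ for $f+z^2$. The group $\Z[t^\Q]/(1+t)$ is free on the $t^\alpha$ with $0\le\alpha<1$. Therefore $L_f$ and $L_g$ have the same signatures if and only if $\Sp(f)\equiv\Sp(g)$ modulo $1+t$.

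\subsection{The $p$-adic invariants}\label{ss:eps}
Let $(p,m)$ be admissible, let $\zeta\in\overline\Q_p$ be a primitive $m$-th root of unity, and put $W=\Z_p[\zeta]$. This is a discrete valuation ring with uniformiser $p$, and we denote its valuation by $v$. By admissibility, $W$ has an involution $a\mapsto\bar a$ with $\bar\zeta=\zeta^{-1}$. It is non-trivial on the residue field.

Put $u=\zeta^{-1}T$ and let $H_\zeta$ be the summand of $H\otimes W$ on which $u-1$ is topologically nilpotent. The eigenvalues of $u$ on $H_\zeta$ are roots of unity of $p$-power order. Given $k\ge0$, choose $c\ge k$ and $r$ so large that $(u^{p^c}-1)^r$ kills $H_\zeta$, and set
\begin{equation}\label{eqn:poly}
A'(u)=\big(u^{p^k}-1\big)^r,\qquad A''(u)=\Big(\frac{u^{p^c}-1}{u^{p^k}-1}\Big)^r.
\end{equation}
These polynomials are coprime over $\Q$. Their kernels $H'$ and $H''$ in $H_\zeta$ are saturated, they do not depend on $c$ and $r$, and $H'\oplus H''$ has finite index in $H_\zeta$.

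\begin{defi}
We set $\varepsilon_{\zeta,k}(L)=\length_W\big(H_\zeta/(H'\oplus H'')\big)\in\Z/2$.
\end{defi}

This number is additive for direct sums, and it depends only on the $W[u]$-module $H_\zeta$. The next lemma shows that it can also be computed rationally.

\begin{lemma}\label{lem:det}
Let $s$ be a perfect sesquilinear form on $H_\zeta$ such that $s(ux,uy)=s(x,y)$. Then $\varepsilon_{\zeta,k}(L)$ is the parity of $v\big(\det s_{|H'\otimes\Q}\big)$, computed in any basis.
\end{lemma}

\begin{proof}
The adjoint of $A'(u)$ is $A'(u^{-1})$, which is $A'(u)$ times a unit. Since $H''\otimes\Q$ is the image of $A'(u)$, it follows that $s(H'',H')=0$. The map from $H_\zeta$ to the conjugate dual $H'^\vee$ given by $s$ is onto, because $H'$ is saturated. Its kernel contains $H''$ and has the same rank, so it equals $H''$. Hence $H_\zeta/(H'\oplus H'')\simeq H'^\vee/H'$, and the length of this module is $v(\det s_{|H'})$. A rational change of basis multiplies the determinant by some $a\bar a$, whose valuation is even.
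\end{proof}

The lemma applies to $s(x,y)=S(x,\bar y)$. This form is perfect on $H_\zeta$ because $L$ is unimodular and $1-T$ is invertible on $H_\zeta$.

\subsection{Completeness of the invariants}

\begin{prop}\label{prop:complete}
A Seifert lattice is metabolic if and only if all the invariants $\sigma_\lambda$ and $\varepsilon_{\zeta,k}$ vanish on it.
\end{prop}

\begin{proof}
Put $V=H\otimes\Q$, and let $U\subset V$ be a $T$-invariant subspace on which $L$ vanishes. By \eqref{eqn:T}, its left and right orthogonals coincide. The quotient $(H\cap U^\perp)/(H\cap U)$ is again a Seifert lattice. The forms defining $\sigma_\lambda$, and the form $s$ on $H'\otimes\Q$, undergo the same reduction by an isotropic subspace. This preserves signatures and changes determinants by factors $\pm a\bar a$. By Lemma \ref{lem:det}, all our invariants are unchanged.

A subspace of half dimension on which $L$ vanishes is its own orthogonal on both sides, so it is $T$-invariant by \eqref{eqn:T}. Thus the invariants vanish on metabolic lattices.

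Conversely, assume that they vanish. After reducing by a maximal $U$, we may assume that $V$ has no non-zero invariant isotropic subspace, and we must show that $V=0$. First, $T$ is semisimple. Otherwise the logarithm of its unipotent part would be a non-zero skew-adjoint nilpotent operator, and the image of its last non-zero power would be invariant and isotropic. So $V$ is the orthogonal sum of the kernels $V_q$ of the cyclotomic polynomials $\Phi_q(T)$.

Let $q\ge3$, let $E=\Q[T]/(\Phi_q)$, and let $E^+$ be its maximal real subfield. On $V_q$ we have $S=\Tr_{E/\Q}h_0$ for a non-degenerate Hermitian or skew-Hermitian form $h_0$ over $E$. Choose $\theta\in E^*$ such that $h=\theta h_0$ is Hermitian. The signatures of $h$ are the numbers $\pm\sigma_\lambda$ with $\lambda$ of order $q$, so they vanish. Hence $h$ has even rank $2l$, and $\delta=(-1)^l\det h\in E^+$ is totally positive.

We claim that $\delta$ is a norm from $E$. By the Hasse norm theorem, it suffices to check this at each finite place $w$ of $E^+$ that does not split in $E$. Let $p$ be the prime below $w$ and write $q=mp^k$ with $p\nmid m$. Complex conjugation lies in the decomposition group of $p$, so $-1$ is a power of $p$ modulo $m$.

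Suppose that $m\ge3$. Then $(p,m)$ is admissible and $E_w/E^+_w$ is unramified, so we must show that $\delta$ has even valuation in $E_w$. For a suitable $\zeta$, the field $E_w$ is the totally ramified extension $\Q_p(\zeta)[u]/(\Phi_{p^k})$ of $\Q_p(\zeta)$. The space $V_q\otimes_EE_w$ is the kernel of $\Phi_{p^k}(u)$ in $H_\zeta\otimes\Q$, and on it $s=\Tr_{E_w/\Q_p(\zeta)}h_0$. The determinant of this trace form is the norm of $\det h_0$ times the $2l$-th power of a constant. By Lemma \ref{lem:det}, the valuation of $\det h_0$ in $E_w$ therefore has parity $\varepsilon_{\zeta,k}-\varepsilon_{\zeta,k-1}=0$, where $\varepsilon_{\zeta,-1}=0$. The same holds for $\delta=\pm\theta^{2l}\det h_0$.

The case $m\le2$ occurs for at most one prime $p$, and this prime has a single place above it. At that place $\delta$ is a norm by Hilbert reciprocity. This proves the claim.

Hermitian forms over $E$ are classified by their rank, their signatures, and their determinant modulo norms (Landherr's theorem, see \cite[Chapter 10]{Sch85}). So $h$ is hyperbolic. An $E$-subspace that is isotropic for $h$ is invariant and isotropic for $L$, since $1-T$ is invertible on it. Hence $V_q=0$.

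We are left with the eigenvalues $\pm1$. Where $T=-(-1)^d$, the form $L$ is alternating and every line is invariant and isotropic, so this eigenspace is zero. Thus $T=(-1)^d$, and $L$ is a symmetric unimodular form over $\Z$ of signature zero. If $H\ne0$, such a form represents zero \cite[Chapter V, Theorem 3]{Ser73}. Therefore $H=0$.
\end{proof}

\section{An A'Campo formula for the $p$-adic invariants}\label{sec:acampo}
We keep the notation of \S\ref{ss:setup} and \S\ref{ss:eps}. The aim of this section is the following formula.

\begin{thm}\label{thm:formula}
For every singularity $f$, every admissible $(p,m)$, every primitive $m$-th root of unity $\zeta\in\overline\Q_p$ and every $k\ge0$, we have $\varepsilon_{\zeta,k}(L_f)=e_f(p,m,k)$.
\end{thm}

The idea is to form the quotient $H_\zeta/(H'\oplus H'')$ at the level of perverse sheaves on $D$. Taking cohomology does not commute with this operation, but duality shows that the error has even length. We begin with an example that will be used in Section \ref{sec:torsion}.

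\begin{ex}\label{ex:ADE}
Take $(p,m,k)=(3,4,0)$ and $d=2$. Only the components $D_j$ with $12\mid N_j$ contribute to \eqref{eqn:e}. Each contributes $\nu_j$ times the sum of $\chi(\Do_{\{j\}})$ and the number of its neighbours whose multiplicity is divisible by $4$. The minimal embedded resolutions of four simple singularities give the following table.
$$
\begin{array}{c|c|c|c|c}
 & f & \text{exceptional }N_i & e_f(3,4,0) & 12\times\text{spectral numbers}\\ \hline
\mathrm A_2 & x^2+y^3 & 2,3,6 & 0 & 10,14\\
\mathrm A_3 & x^2+y^4 & 2,4 & 0 & 9,12,15\\
\mathrm E_6 & x^3+y^4 & 3,4,8,12 & 0 & 7,10,11,13,14,17\\
\mathrm D_7 & x^2y+y^6 & 3,5,6,12 & 1 & 7,9,11,12,13,15,17
\end{array}
$$
Indeed, the curve of multiplicity $12$ has three neighbours, with multiplicities $1,3,8$ for $\mathrm E_6$ and $1,5,6$ for $\mathrm D_7$. Note that
\begin{equation}\label{eqn:ADE}
\Sp(\mathrm D_7)+\Sp(\mathrm A_2)=\Sp(\mathrm E_6)+\Sp(\mathrm A_3),
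\end{equation}
whereas the corresponding sums of the numbers $e(3,4,0)$ differ.
\end{ex}

\subsection{Nearby cycles}
We use perverse sheaves of $W$-modules for the middle perversity, constructible with respect to the strata $\Do_J$. Such a sheaf is \emph{torsion-free} if multiplication by $p$ is a monomorphism. Let $\DD$ be Verdier duality followed by conjugation of scalars. It is an exact anti-equivalence of the category of torsion-free perverse sheaves \cite[\S3.3]{BBD}. The suitably shifted nearby and vanishing cycle functors are exact on perverse sheaves \cite[Chapter 6]{Sch03}.

A'Campo's second model, see \cite{AC75} and \cite[\S5]{CFP}, presents the open Milnor fibre as an oriented topological manifold $F$ with a proper map $\rho:F\to D$. The monodromy is an orientation-preserving homeomorphism of $F$ over $D$. The complex
$$\cP=R\rho_*W_F[n]$$
is the perverse sheaf of nearby cycles. It is torsion-free, since its reduction modulo $p$ is the perverse sheaf of nearby cycles over the residue field. We denote its monodromy by $T$. Poincar\'e duality on $F$ gives an isomorphism $\cP\simeq\DD\cP$ under which $\DD T=T^{-1}$.

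On the cohomology of the stalks along $\Do_J$, the order of $T$ divides $N_J=\gcd(N_j,\,j\in J)$. Hence $T^N-1$ is nilpotent on $\cP$, where $N$ is a common multiple of the $N_i$. So $\cP$ has a summand $\cP_\zeta$ on which $u-1$ is topologically nilpotent, with $u=\zeta^{-1}T$. It is supported on the union of the $D_i$ with $m\mid N_i$, which is compact. Moreover $\cP_\zeta\simeq\DD\cP_\zeta$, with $\DD u=u^{-1}$.

Since the singularity is isolated and $m>1$, the complex $R\Gamma(D,\cP_\zeta)$ is the module $H_\zeta$ placed in degree $0$. The self-duality of $\cP_\zeta$ induces on it a perfect sesquilinear form $s$ preserved by $u$.

\subsection{The gluing sheaf}
Choose $c$ and $r$ in \eqref{eqn:poly} so large that $A'A''$ kills $\cP_\zeta$. Let $\cP'$ and $\cP''$ be the perverse kernels of $A'(u)$ and $A''(u)$ on $\cP_\zeta$. Their intersection is torsion-free and is killed by the resultant of $A'$ and $A''$, so it is zero. We set
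$$\cG=\cP_\zeta/(\cP'\oplus\cP'').$$
This perverse sheaf is killed by the same resultant, hence by a power of $p$.

\begin{lemma}\label{lem:global}
$\varepsilon_{\zeta,k}(L_f)=\ell\big(R\Gamma(D,\cG)\big)$.
\end{lemma}

\begin{proof}
The quotient $\cP_\zeta/\cP'$ embeds in $\cP_\zeta$ through $A'(u)$, so it is torsion-free. Duality gives an exact sequence of torsion-free perverse sheaves
$$0\to\DD(\cP_\zeta/\cP')\to\cP_\zeta\to\DD\cP'\to0.$$
The polynomials $A'$ and $A''$ are invariant under $u\mapsto u^{-1}$ up to units. Thus the first term is killed by $A''$, and it lies in $\cP''$. The last term is killed by $A'$ and is torsion-free, so $\cP''$ maps to zero in it. Hence $\DD\cP'\simeq\cP_\zeta/\cP''$, and we obtain an exact sequence
$$0\to\cP'\to\DD\cP'\to\cG\to0.$$

Put $C=R\Gamma(D,\cP')$. As the supports are compact, $R\Gamma(D,\cG)$ is the cone of a map from $C$ to its conjugate derived dual $C^\vee$. Rationally, $C$ is $H'\otimes\Q$ placed in degree $0$, and this map is the restriction of $s$. Since $W$ is a discrete valuation ring, we have $C\simeq\Lambda\oplus C_0$, where $\Lambda$ is a lattice in $H'\otimes\Q$ and $C_0$ has cohomology of finite length. The composite $\Lambda\to C\to C^\vee\to\Lambda^\vee$ gives
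$$v(\det s_{|\Lambda})\equiv\ell(C_0)+\ell\big(R\Gamma(D,\cG)\big)+\ell(C_0^\vee)\pmod 2.$$
Now $\ell(C_0^\vee)=\ell(C_0)$, and we conclude by Lemma \ref{lem:det}.
\end{proof}

\subsection{The local computation}
For $i,j\in I$, put $w_{ij}=p^{\min(\nu_i,k)}\max(\nu_j-k,0)$ if $m$ divides both $N_i$ and $N_j$, and $w_{ij}=0$ otherwise.

\begin{lemma}\label{lem:local}
For $x\in\Do_J$, the parity $\ell(\cG_x)$ is that of the sum of the $w_{ij}$ over the ordered pairs $(i,j)$ with $\{i,j\}=J$. In particular, it vanishes if $|J|\ge3$.
\end{lemma}

\begin{proof}
Choose analytic coordinates at $x$ in which $f=\prod_{j\in J}x_j^{N_j}$. Given $Q\subset J$, apply successively, for each $j\in J$, the perverse vanishing cycles of $x_j$ if $j\in Q$, and its perverse nearby cycles if $j\notin Q$. Starting from a perverse sheaf that is constructible for the coordinate stratification, we get a shifted local system on $\Do_J$. Let $\Theta_Q$ denote its fibre at $x$. This is an exact $W$-linear functor to $W$-modules. The triangles relating restriction, nearby cycles and vanishing cycles give
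\begin{equation}\label{eqn:stalk}
\ell(\cG_x)\equiv\sum_{Q\subset J}\length\Theta_Q(\cG)\pmod2.
\end{equation}

We first show that
\begin{equation}\label{eqn:quiver}
\Theta_Q(\cP)\simeq W[T]\Big/\Big(\prod_{i\in Q}(T^{N_i}-1)\Big).
\end{equation}
Let $R=W[\tau]/((\tau^N-1)^b)$, where $b\ge d$ is so large that $(T^N-1)^b$ kills $\cP$. Let $\cL$ be the pull-back by $f$ of the free $R$-local system of rank one on $\C^*$ with monodromy $\tau$, and let $\jmath$ be the inclusion of $M\setminus D$. Both $\jmath_!\cL[d]$ and $R\jmath_*\cL[d]$ are perverse. The cone of the natural map between them is the restriction of $R\jmath_*\cL[d]$ to $D$, which is the cone of $T\otimes\tau-1$ on $\cP\otimes_WR$. Therefore the cokernel of this natural map is $\cP$, with $\tau$ acting as $T^{-1}$.

In one variable, the map from $\jmath_!$ to $R\jmath_*$ is the identity on nearby cycles, and it is the monodromy minus the identity on vanishing cycles. Applying this to each variable, as in \cite{GGM85}, we see that $\Theta_Q$ transforms the natural map into the multiplication by $\prod_{i\in Q}(\tau^{N_i}-1)$ on $R$. This proves \eqref{eqn:quiver}.

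On the $\zeta$-summand, $T^{N_i}-1=\zeta^{N_i}u^{N_i}-1$ is a unit if $m\nmid N_i$. If $m\mid N_i$, it is a unit times $g'_ig''_i$, where
$$g'_i=u^{p^{\min(\nu_i,k)}}-1\qquad\text{and}\qquad g''_i=\big(u^{p^{\nu_i}}-1\big)/g'_i.$$
Let $g'$ and $g''$ be the products of these polynomials over the $i\in Q$ with $m\mid N_i$. Then $\Theta_Q(\cP_\zeta)=W[u]/(g'g'')$. In this ring, the kernels of $A'$ and $A''$ are the ideals generated by $g''$ and $g'$, respectively. By exactness,
$$\Theta_Q(\cG)=W[u]/(g',g'').$$
The length of this module is the valuation of the resultant of $g'$ and $g''$, and the resultant is multiplicative in both arguments. If $\nu_j\le k$, then $g''_j=1$. If $\nu_j>k$, then $g''_j\equiv p^{\nu_j-k}$ modulo $g'_i$. In both cases the resultant of $g'_i$ and $g''_j$ has valuation $w_{ij}$. Hence
$$\length\Theta_Q(\cG)=\sum_{(i,j)\in Q^2}w_{ij}.$$
In \eqref{eqn:stalk}, the term $w_{ij}$ thus occurs $2^{|J\setminus\{i,j\}|}$ times. This number is odd exactly when $J=\{i,j\}$.
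\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The sheaf $\cG$ is constructible with compact support. So $\ell(R\Gamma(D,\cG))$ is the sum over the strata of $\chi(\Do_J)\,\ell(\cG_x)$, with $x\in\Do_J$. Now apply Lemmas \ref{lem:global} and \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:formula}, the numbers $e_f(p,m,k)$ depend only on $L_f$. Proposition \ref{prop:complete} applied to $L_f\oplus(-L_g)$, together with \eqref{eqn:sign} and Theorem \ref{thm:formula}, shows that (ii) and (iii) are equivalent. The remaining assertions follow from Theorem \ref{thm:QL}.
\end{proof}

\section{The motivic Milnor fibre}\label{sec:motivic}
In the formula for $\cS_f$, the double intersections carry a factor $1-\LL$, so Euler characteristics do not see them. We recover them from the boundaries of the open strata, by means of the weight filtration.

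\subsection{A Grothendieck ring}\label{ss:ring}
Let $\hat\mu=\varprojlim\mu_N$. Consider the Grothendieck ring of complex varieties with a good action of $\hat\mu$ through some $\mu_N$. Besides the scissor relations, we impose that the class of $Y\times\C^r$ does not depend on the chosen lift of the action on $Y$. Let $\Mmu$ be the localisation of this ring at the class $\LL$ of the affine line.

As in \cite[\S3.3]{CFP}, we allow arbitrary lifts. Theorem \ref{thm:A} then also holds for the finer rings in which only linear lifts are allowed or $\LL$ is not inverted. It holds as well for the ring of varieties over $\C^*$ used in \cite{CFP}, by taking the fibre over $1$.

Each $\Do_J$ has a natural unramified $\mu_{N_J}$-cover $\tDo_J$. If locally $f=f_0\prod_{j\in J}x_j^{N_j}$ with $f_0$ a unit, this cover is given by $z^{N_J}f_0=1$. The motivic Milnor fibre at the origin is
\begin{equation}\label{eqn:Sf}
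\cS_f=\sum_J(1-\LL)^{|J|-1}\big[\tDo_J\big]\in\Mmu,
\end{equation}
where $J$ runs over the subsets containing the index of an exceptional component \cite{DL02}. The spectrum $\Sp(f)$ is the Hodge spectrum of $(-1)^n(\cS_f-1)$, see \cite{DL98}.

\subsection{Classes of odd weight on fixed loci}
For a character $\lambda$ of $\hat\mu$ of finite order and a $\hat\mu$-variety $Y$, put
$$o_\lambda(Y)=\sum_i\ \sum_{w\text{ odd}}\dim\Gr_wH^i_c(Y,\C)_\lambda\in\Z/2,$$
where $\Gr$ refers to the weight filtration. Fix a prime $p$. For $k\ge0$, let $\Gamma_k$ be the subgroup of index $p^k$ in the pro-$p$ part of $\hat\mu$.

\begin{lemma}\label{lem:measure}
The map $Y\mapsto o_\lambda(Y^{\Gamma_k})$ induces a group homomorphism $o_{\lambda,k}:\Mmu\to\Z/2$ such that $o_{\lambda,k}(\LL\xi)=o_{\lambda,k}(\xi)$ for all $\xi$.
\end{lemma}

\begin{proof}
The map is additive. Let $Y\times\C^r$ carry any lift of the action on $Y$, and consider the equivariant projection $\pi:(Y\times\C^r)^{\Gamma_k}\to Y^{\Gamma_k}$. Each fibre is the fixed locus of a finite $p$-group acting on $\C^r$. It is smooth, and by Smith theory it is acyclic modulo $p$, hence acyclic over $\Q$.

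Stratify $Y^{\Gamma_k}$ by invariant subvarieties over which $\pi$ is smooth of constant relative dimension. Over a stratum where this dimension is $b$, the trace map gives $R\pi_!\Q\simeq\Q(-b)[-2b]$. A Tate twist preserves the parity of weights, so the source and the target of $\pi$ have the same $o_\lambda$. This shows that the second relation is respected and that multiplication by $\LL$ has no effect. In particular, the map extends to the localisation.
\end{proof}

\begin{lemma}\label{lem:odd}
Let $\lambda$ have order $q>1$ dividing $N_i$. Then
$$o_\lambda\big(\tDo_{\{i\}}\big)\equiv n\,\chi\big(\Do_{\{i\}}\big)+\sum_{j\ne i,\ q\mid N_j}\chi\big(\Do_{\{i,j\}}\big)\pmod2.$$
\end{lemma}

\begin{proof}
The $\lambda$-part of $H_c^*(\tDo_{\{i\}})$ is $H^*_c(\Do_{\{i\}},\cL_\lambda)$ for a local system $\cL_\lambda$ of rank one and finite order. Its monodromy around $D_j$ is trivial exactly when $q\mid N_j$. Let $I_q=\{j:q\mid N_j\}$. For $i\in J\subset I_q$, put $U_J=D_J\setminus\bigcup_{j\notin I_q}D_j$. The local system extends to $U_{\{i\}}$. By inclusion and exclusion, $o_\lambda(\tDo_{\{i\}})$ is the parity of the total dimension of the odd weight parts of the $H_c^*(U_J,\cL_\lambda)$, for $i\in J\subset I_q$.

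The variety $D_J$ is smooth and projective of dimension $b=d-|J|$, and $\cL_\lambda$ has non-trivial monodromy around every component of $D_J\setminus U_J$. Therefore $H_c^w(U_J,\cL_\lambda)=H^w(U_J,\cL_\lambda)$, and this space is pure of weight $w$. By Poincar\'e duality and complex conjugation, the dimensions in degrees $w$ and $2b-w$ agree. If $b$ is even, the odd degrees cancel in pairs modulo $2$. If $b$ is odd, the even degrees do. In both cases the dimension of the odd weight part has the parity of $b\,\chi(U_J)$.

Since $U_J$ is the union of the $\Do_K$ with $J\subset K\subset I_q$, we obtain
$$o_\lambda\big(\tDo_{\{i\}}\big)\equiv\sum_{i\in K\subset I_q}\chi(\Do_K)\sum_{i\in J\subset K}(d-|J|).$$
For $|K|=l+1$, the inner sum equals $n2^l-l2^{l-1}$. This is $n$ for $l=0$, odd for $l=1$, and even for $l\ge2$.
\end{proof}

\subsection{Recovering the concordance class}

\begin{proof}[Proof of Theorem \ref{thm:A}]
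The class $\cS_f$ determines $\Sp(f)$, and hence also $\det(1-T)$. By Theorem \ref{thm:B}, it remains to show that it determines $e_f(p,m,k)$. Fix an admissible pair $(p,m)$, and consider only the indices $i$ with $m\mid N_i$. For $0\le a<b$, define elements of $\Z/2$ by
$$c_a=\sum_{\nu_i=a}\chi\big(\Do_{\{i\}}\big),\qquad c_{a,b}=\sum_{\nu_i=a,\ \nu_j=b}\chi\big(\Do_{\{i,j\}}\big).$$
In \eqref{eqn:e}, the pairs $(i,j)$ and $(j,i)$ cancel if $i\ne j$ and $\nu_i=\nu_j$. Thus $e_f(p,m,k)$ is a linear combination of the $c_a$ and the $c_{a,b}$, with coefficients independent of $f$.

If $\lambda$ has order $mp^r$, then by \eqref{eqn:Sf} the $\lambda$-part of $\cS_f$ has Euler characteristic congruent to $\sum_{a\ge r}c_a$. So $\cS_f$ determines the $c_a$.

The group $\Gamma_k$ acts trivially on $\tDo_{\{i\}}$ if $\nu_i\le k$, and without fixed points otherwise. For $r\le k$, Lemmas \ref{lem:measure} and \ref{lem:odd} therefore give
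$$o_{\lambda,k}(\cS_f)=\sum_{r\le\nu_i\le k}o_\lambda\big(\tDo_{\{i\}}\big)=n\sum_{r\le a\le k}c_a+\sum_{r\le a\le k<b}c_{a,b}.$$
Indeed, the double intersections with $\nu_i$ and $\nu_j$ both between $r$ and $k$ are counted twice. So $\cS_f$ determines the last sum for all $r\le k$. Taking differences in $r$ gives $\sum_{b>k}c_{r,b}$ for all $r\le k$. Taking differences in $k$ then gives every $c_{a,b}$.
\end{proof}

\begin{cor}\label{cor:galois}
Let $f$ be a singularity in $d\ge3$ variables, and let $f^\gamma$ be obtained by applying an automorphism $\gamma$ of the field $\C$ to its coefficients. Then the Milnor fibrations of $f$ and $f^\gamma$ are concordant.
\end{cor}

\begin{proof}
Conjugating a resolution of $f$ gives a resolution of $f^\gamma$. The multiplicities and the Euler characteristics of the exceptional strata are unchanged, so the numbers \eqref{eqn:e} agree. The covers $\tDo_J$ are conjugated together with the actions of the group schemes $\mu_{N_J}$. The Hodge numbers of their eigenspaces are computed by algebraic logarithmic forms on equivariant compactifications, so they are unchanged. Hence $\Sp(f^\gamma)=\Sp(f)$ by \eqref{eqn:Sf}, and Theorem \ref{thm:B} applies.
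\end{proof}

\section{Torsion in the cobordism group}\label{sec:torsion}
By Example \ref{ex:ADE} and Proposition \ref{prop:complete}, the combination $\mathrm D_7+\mathrm A_2-\mathrm E_6-\mathrm A_3$ has order two in the Witt group. In this section, we turn this relation into a pair of singularities and into infinitely many independent torsion classes of knots. We write $e_f(m)$ for $e_f(3,m,0)$.

\subsection{Adding a variable}

\begin{lemma}\label{lem:susp}
Let $m$ be $4$ times a product, possibly empty, of distinct primes congruent to $7$ modulo $12$. Then $(3,m)$ is admissible. Let $q\equiv7\pmod{12}$ be a prime that divides neither $m$ nor the order of any monodromy eigenvalue of $f$. Then $e_{f+z^q}(mq)=e_f(m)$.
\end{lemma}

\begin{proof}
If $l\equiv7\pmod{12}$ is prime, then $(l-1)/2$ is odd and $3^{(l-1)/2}\equiv-1\pmod l$. The product $b$ of these exponents, over the odd prime factors $l$ of $m$, is odd and satisfies $3^b\equiv-1\pmod m$.

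Let $\zeta$ and $\kappa$ have orders $m$ and $q$, and put $W=\Z_3[\zeta\kappa]$. Over $W$, the Milnor lattice of $z^q$ splits into modules of rank one with eigenvalues $\kappa^a$, $0<a<q$. By the assumption on $q$, only $a=1$ contributes to the $\zeta\kappa$-summand of the tensor product with $H_f$. So $(H_{f+z^q})_{\zeta\kappa}\simeq(H_f)_\zeta\otimes W$ as $W[u]$-modules. This extension of scalars is unramified, so it preserves lengths. We conclude by Theorem \ref{thm:formula}.
\end{proof}

Suppose that $q$ and $q'$ are distinct odd primes that divide the order of no eigenvalue of $f$. Then every eigenvalue of
\begin{equation}\label{eqn:sphere}
f+z_1^q+z_2^{q'}+z_3^2+\dots+z_r^2,\qquad r\ge2,
\end{equation}
has order divisible by $qq'$. Hence $\det(1-T)=1$, and the link of \eqref{eqn:sphere} is a homotopy sphere.

\subsection{Two surface singularities}
Let $P_1,P_2\in\C[x,y,z]$ be homogeneous of degree $12$, each defining a plane curve with exactly two singular points, both outside the line $z=0$. We require these points to be of types $\mathrm D_7,\mathrm A_2$ for $P_1$, and $\mathrm E_6,\mathrm A_3$ for $P_2$.

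Such curves exist. The first singularity in each pair is determined by its $6$-jet and the second by its $4$-jet, and in degree $12$ these jets can be prescribed at two given points. The forms of degree $12$ vanishing to orders $7$ and $5$ at these points have no other common zero. By Bertini's theorem, a general curve with the prescribed jets is smooth elsewhere.

\begin{prop}\label{prop:pair}
The singularities $f_1=P_1+z^{19}$ and $f_2=P_2+z^{19}$ have the same spectrum, and their eigenvalues have order dividing $12\cdot19$. Moreover $e_{f_1}(76)=1$ and $e_{f_2}(76)=0$.
\end{prop}

\begin{proof}
Let $f=P+z^{19}$ be one of these germs. Its critical point is isolated, since $z$ does not vanish at the singular points of the curve $P=0$. Let $g$ run over the normal forms of Example \ref{ex:ADE} for these two points. Each $g$ is weighted homogeneous of degree $1$ with weights $\omega_1,\omega_2\in\frac1{12}\Z$. In this case, Steenbrink's formula for a homogeneous polynomial with one-dimensional critical locus plus a power of a linear form, see \cite[\S6]{St89} and \cite{Sai91}, reads
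$$\Sp(f)=\Sp(z^{12})^3+\big(\Sp(z^{19})-\Sp(z^{12})\big)\sum_g\Sp(g).$$
Together with \eqref{eqn:ADE}, this proves the first sentence.

Let $\zeta$ have order $76$ and put $W=\Z_3[\zeta]$. Blow up the origin. The cohomology of the Milnor fibre of $f$ is that of the nearby cycles on the exceptional plane. Outside the two singular points of the curve, the divisor of $f$ has normal crossings with multiplicities $12$ and $1$, so the $\zeta$-summand of the nearby cycles vanishes. Hence $(H_f)_\zeta$ is the direct sum of the $\zeta$-summands of the cohomology of the two local Milnor fibres.

At each of these points, $f$ is $z^{12}(g(x,y)+z^7)$ in suitable coordinates. This polynomial is weighted homogeneous with positive weights, so its Milnor fibre is the affine surface $z^{12}g+z^{19}=1$. The map
$$(x,y,z)\mapsto(z^{12\omega_1}x,\ z^{12\omega_2}y,\ z)$$
identifies this surface, compatibly with the monodromy, with the complement of the curve $z=0$ in the surface $g+z^{19}=1$. The monodromy on the removed curve has order dividing $12$. By the Gysin sequence, removing it does not change the $\zeta$-summand.

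Thus $(H_f)_\zeta\simeq\bigoplus_g(H_{g+z^{19}})_\zeta$ as $W[u]$-modules. Theorem \ref{thm:formula} and Lemma \ref{lem:susp} give $e_f(76)=\sum_ge_g(4)$, and Example \ref{ex:ADE} gives the stated values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) For $d=3$, take $f_1$ and $f_2$. For $d=4$, add $z_1^7$ to both. For $d=5$, add $z_1^7+z_2^{31}$. The spectra remain equal. By Lemma \ref{lem:susp}, the invariants $e(76\cdot7)$ and $e(76\cdot7\cdot31)$, respectively, still differ. So the Milnor fibrations are not concordant, by Theorem \ref{thm:B}. For $d>5$, we also add squares, which changes the two Seifert forms by a common sign. For $d\ge5$, the germs have the form \eqref{eqn:sphere}, so their links are homotopy spheres.

(ii) Let $G\subset C_{2d-3}$ be the subgroup in question. By Theorem \ref{thm:QL}, it is a countable group of Witt classes of Seifert lattices. The signatures define a homomorphism $\sigma:G\to\bigoplus_\lambda\Z$. Its image is free, and its kernel is killed by $2$ by Proposition \ref{prop:complete}. Hence $G\simeq\operatorname{im}\sigma\oplus\ker\sigma$. It remains to show that the first summand has infinite rank and that the second is infinite. Adding squares as above, we may assume that $d=4$ and use only germs of the form \eqref{eqn:sphere}.

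By Dirichlet's theorem, there are infinitely many pairwise disjoint pairs $\{q,q'\}$ of primes congruent to $7$ modulo $12$. For each such pair and each $g$ from Example \ref{ex:ADE}, let $[g]_{q,q'}\in G$ be the class of the link of $g+z_1^q+z_2^{q'}$.

The eigenvalues of $\mathrm A_2+z_1^q+z_2^{q'}$ are simple and have order $6qq'$, so each carries the signature $\pm1$. The elements $\sigma([\mathrm A_2]_{q,q'})$ are therefore non-zero with disjoint supports, and $\operatorname{im}\sigma$ has infinite rank.

By \eqref{eqn:sign} and \eqref{eqn:ADE}, the classes
$$\xi_{q,q'}=[\mathrm D_7]_{q,q'}+[\mathrm A_2]_{q,q'}-[\mathrm E_6]_{q,q'}-[\mathrm A_3]_{q,q'}$$
lie in $\ker\sigma$. By Lemma \ref{lem:susp}, the homomorphism $e(4qq')$ takes the value $1$ on $\xi_{q,q'}$. It vanishes on the classes attached to the other pairs, which involve no eigenvalue of order divisible by $q$. Hence the $\xi_{q,q'}$ are linearly independent over $\Z/2$.
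\end{proof}

\end{document}
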